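\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\PP{\mathbb P}\newcommand\C{\mathbb C}\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}\newcommand\F{\mathbb F}
\newcommand\eps{\varepsilon}\newcommand\bra{\langle}\newcommand\ket{\rangle}
\newcommand\cZ{\mathcal Z}
\DeclareMathOperator\Aut{Aut}\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\CT{CT}\DeclareMathOperator\gr{gr}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{exa}{Example}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Zeta functions from the elliptic Hall algebra]{Zeta functions of curves on toric surfaces from the elliptic Hall algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

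\begin{abstract}
We compute exactly the average zeta function of the curves with an arbitrary Newton polygon and fixed generic boundary points. Equivalently, we find their full refined series of stable pairs. The answer is a connected pairing in the elliptic Hall algebra. It follows that, on average, the functional equation extends to a symmetry permuting $qT$, $T^{-1}$ and $q^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

A linear system of curves on a surface has a refined invariant in two variables, the generating series of the $\chi_{-y}$ genera (or the point counts) of its relative Hilbert schemes. It was studied by G\"ottsche and Shende \cite{GS}, and for integral curves it is a series of stable pairs \cite{PT}. The tropical polynomials of Block and G\"ottsche \cite{BG} depend on one variable only. Filippini and Stoppa \cite{FS} obtained those of genus zero from wall-crossing in the quantum torus, and suggested in their section 5.4 that these are motivic counts of sheaves.

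Our aim is to compute the entire two-variable series, for every lattice polygon $\Delta$. We consider the curves $C_f$ with Newton polygon $\Delta$ which meet the toric boundary in a fixed generic set of rational points. They are integral, of arithmetic genus $g$, and they form an affine space $B$ of dimension $g$. Over $\F_q$ we write
\begin{equation}\label{zeta}
\sum_{j\geq 0}\#C_f^{[j]}(\F_q)\,T^j=\frac{L_f(T)}{(1-T)(1-qT)},
\end{equation}
so that $L_f$ is the usual $L$-polynomial when $C_f$ is smooth. Our main result, Theorem \ref{main}, is the identity
\begin{equation}\label{intro}
\frac1{q^g}\sum_{f\in B(\F_q)}L_f(T)=T^g\,\Omega_\Delta(qT,\,T^{-1},\,q^{-1}).
\end{equation}
Here $\Omega_\Delta(q_1,q_2,q_3)$ is a Laurent polynomial given by an explicit constant term. It is the connected part of the pairing, in the elliptic Hall algebra, of two elements attached to the two halves of $\partial\Delta$. The formula holds for any number of points $j$, with no ampleness hypothesis and no error term. It covers, for instance, plane curves of every degree.

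The polynomial $\Omega_\Delta$ is symmetric in its three arguments. Exchanging the first two is the functional equation of $L_f$. The other permutations mix $T$ with the size of the field, and have no meaning for a single curve. One consequence is that the \emph{Euler characteristics} of the relative Hilbert schemes determine the \emph{Hodge--Deligne polynomial} of the relative compactified Jacobian (Corollary \ref{hodge}).

In section \ref{algebra} we define the curves and $\Omega_\Delta$. In section \ref{traces} we introduce a trace on the regular bimodule of the affine Hecke algebra, weighted by two parameters $a,b$. We show that for $ab=q$ it is the pairing of the elliptic Hall algebra (Proposition \ref{pairing}); a computation in rank two is left to the Appendix. In section \ref{spectral} we show that the connected part of the same trace counts sheaves $F$ on the curves $C_f$ with weight $a^{h^0(F)}b^{h^1(F)}$ (Proposition \ref{BN}). Section \ref{results} combines the two results, and ends with examples and with the specialization which recovers the invariants of \cite{FS}.

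Much is known in one variable. Bousseau interpreted the Block--G\"ottsche and Filippini--Stoppa invariants in higher genus Gromov--Witten theory \cite{B1,B2}, and proved a correspondence with sheaves on $\PP^2$ \cite{B3}. Nicaise, Payne and Schroeter \cite{NPS} related tropical multiplicities to $\chi_{-y}$ genera in genus one; see also \cite{GHZ} for counts of spectral curves through mirror symmetry. In two variables, Zhao \cite{Zh} has recently compared stable pairs with sheaves on local $\PP^2$ and local $\PP^1\times\PP^1$. Formula \eqref{intro} is a multiplicative counterpart of the formula conjectured by Hausel, Letellier and Rodriguez-Villegas \cite{HV,HLV}, read in terms of stable pairs as in \cite{CDP}. Its symmetry is of the kind predicted by Nekrasov and Okounkov \cite{NO}.

Several ideas in the proof come from elsewhere. Inserting $q^{h^0}$ in a trace to produce zeta functions is the method of Jacquet and Zagier \cite{JZ}. Our use of characters to extract a connected part follows \cite{HV}, and the count of bundles on $\PP^1$ is in the spirit of Mellit \cite{Me}. The link between braids on a torus and the elliptic Hall algebra is due to Morton and Samuelson \cite{MS1,MS2}; see also Gorsky and Negu\c t \cite{GN}. Kivinen and Tsai \cite{KT} used this algebra to compute local orbital integrals.

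\section{Curves and the elliptic Hall algebra}\label{algebra}

Let $\Delta\subset\R^2$ be a two-dimensional convex lattice polygon with $g$ interior lattice points. Let $m_1,\dots,m_n$ be the primitive steps of its boundary, taken anticlockwise. The outward normal to $m_i=(m_i',m_i'')$ is $v_i=(m_i'',-m_i')$. We call $I\subset\{1,\dots,n\}$ \emph{closed} if $\sum_{i\in I}v_i=0$. For $m=(m',m'')$ we write $\xi^m=x^{m'}y^{m''}$.

\begin{defn}
Let $k$ be a field. A tuple $t\in(k^*)^n$ with $\prod t_i=1$ is \emph{generic} if $t_i\neq t_j$ whenever $i\ne j$ and $m_i=m_j$, and $\prod_{i\in I}t_i\neq1$ for every proper nonempty closed $I$. We let $B_t$ be the space of $f\in k[x^{\pm1},y^{\pm1}]$ with Newton polygon $\Delta$, up to scalars, whose terms on the side of direction $m$ add up to a scalar multiple of a monomial times $\prod_{m_i=m}(1+t_i\xi^{m})$.
\end{defn}

\noindent Generic tuples exist over all large finite fields. The space $B_t$ is an affine space of dimension $g$. A proper factor of $f\in B_t$ would give a Minkowski summand of $\Delta$, and so a proper closed $I$ with $\prod_I t_i=1$. Hence for generic $t$ the closure $C_f$ of $\{f=0\}$ in the toric surface of $\Delta$ is geometrically integral. It has arithmetic genus $g$, avoids the torus fixed points, and meets the boundary transversally in $n$ rational points.

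From now on we choose coordinates in which no side of $\Delta$ is horizontal. We call $v=(r,d)$ \emph{positive} if $r>0$; its \emph{slope} is $d/r$. For each $i$, either $v_i$ or $-v_i$ is positive.

Let $q_1,q_2,q_3$ be variables with $q_1q_2q_3=1$, and set
\[
\kappa=\prod_{l=1}^3(q_l-1),\qquad \zeta(z,z')=\prod_{l=1}^3(z-q_lz'),\qquad \psi(u)=\prod_{l=1}^3\frac{1-u/q_l}{1-q_lu}.
\]
Consider the free algebra over $\Q(q_1,q_2)$ on symbols $e_d$, $d\in\Z$. We identify the word $e_{d_1}\cdots e_{d_r}$ with the monomial $z_1^{d_1}\cdots z_r^{d_r}$. Words of different lengths are declared orthogonal. For Laurent polynomials $A,B$ in $r$ variables we put
\begin{equation}\label{form}
\bra A,B\ket=\kappa^{-r}\CT\Big[A(z^{-1})\sum_{\sigma\in S_r}\frac{\sigma(BW)}{W}\Big],\qquad W=\prod_{i<j}\frac{\zeta(z_j,z_i)}{z_j-z_i}.
\end{equation}
Here $\sigma(W)/W$ is the product of the $\psi(z_i/z_j)$ over $i<j$ with $\sigma^{-1}(i)>\sigma^{-1}(j)$. Each factor is expanded in nonnegative powers of $z_i/z_j$, and $\CT$ denotes the constant term.

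For positive primitive $v$ we define $P_v$ recursively, starting from $P_{(1,d)}=e_d$. Any other such $v$ is uniquely a sum $u+u'$ of positive vectors with $|\det(u,u')|=1$, where $u$ has the larger slope. We set
\begin{equation}\label{Pv}
P_v=P_uP_{u'}-P_{u'}P_u.
\end{equation}
Up to the usual changes of convention, the quotient of the free algebra by the radical of \eqref{form} is the positive half $\mathcal E$ of the elliptic Hall algebra, \eqref{form} is its bialgebra pairing, and the $P_v$ are among its standard generators (\cite{BS}; \cite{Ne} sections 3 and 4). We use this identification only in section \ref{wall}.

\begin{defn}\label{Omega}
For $I\subset\{1,\dots,n\}$ let $P^\pm_I$ be the product, in order of decreasing slope, of the $P_{\pm v_i}$ for which $i\in I$ and $\pm v_i$ is positive. Define the \emph{connected pairings} $Z^c_I$ by
\begin{equation}\label{conn}
\bra P^-_I,P^+_I\ket=\sum_{I=J_1\sqcup\dots\sqcup J_l}Z^c_{J_1}\cdots Z^c_{J_l},
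\end{equation}
summing over unordered partitions of $I$. We set $\Omega_\Delta=\kappa\,Z^c_{\{1,\dots,n\}}$.
\end{defn}

\noindent Both $\bra P^-_I,P^+_I\ket$ and $Z_I^c$ vanish unless $I$ is closed. By construction $\Omega_\Delta$ is symmetric in $q_1,q_2,q_3$ and lies in $\Z[q_1^{\pm1},q_2^{\pm1},\kappa^{-1}]$.

\section{Weighted traces}\label{traces}

Let $s$ be a parameter, $q=s^2$ and $\eps=s-s^{-1}$. Let $\mathcal B$ be the vector space with basis the bijections $w\colon\Z\to\Z$ such that $w(i+r)=w(i)+r$. Write $s_i$ for the periodic transposition of $i$ and $i+1$ (there are none if $r=1$). We define operators on $\mathcal B$ by $(\pi w)(i)=w(i-1)$ and
\begin{equation}\label{sigma}
\sigma_iw=\begin{cases}ws_i+\eps w&\text{if }w(i)<w(i+1),\\ ws_i&\text{if }w(i)>w(i+1).\end{cases}
\end{equation}
They generate the extended affine Hecke algebra $\mathcal H$: the operator $\sigma_i^{-1}=\sigma_i-\eps$ is multiplication by a standard generator. For $A\in\mathcal H$ let $A'$ be its conjugate by $w\mapsto w^{-1}$. The two actions commute, and make $\mathcal B$ the regular bimodule. Set
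\[
h^0(w)=\#\{i>0:w(i)\leq0\},\qquad h^1(w)=\#\{i\leq0:w(i)>0\},
\]
and let $\omega$ be the diagonal operator with entries $a^{h^0(w)}b^{h^1(w)}$.

\begin{defn}
The \emph{weighted trace} of $A,B\in\mathcal H$ is $\cZ(A,B)=\Tr(AB'\omega)$.
\end{defn}

\noindent This is a power series in $a,b$. Elements of $\mathcal H$ have bounded matrix entries, with boundedly many nonzero ones in each row and column. The entries of $\omega$ are summable for $|a|,|b|<1$. So in this range $\cZ$ converges absolutely and the trace is cyclic. Exchanging $A$ and $B$ exchanges $a$ and $b$. Since $\omega$ commutes with $\sigma_1,\dots,\sigma_{r-1}$, the value of $\cZ$ is unchanged when $A$ or $B$ is conjugated by a \emph{finite braid}, that is, a word in these generators and their inverses.

A loop $\gamma$ of configurations of $r$ points in $\C/\Z$ defines an element of $\mathcal H$. We call the real part of a point its \emph{position} and the imaginary part its \emph{height}, and we require that no initial position be an integer. The lifts of the positions to $\R$ are labelled increasingly by $\Z$, those in $(0,1)$ receiving the labels $1,\dots,r$. A crossing of positions contributes $\sigma_i$ if the higher point comes from the left, and is then called positive; otherwise it contributes $\sigma_i^{-1}$. A point moving rightwards through $0$ contributes $\pi$. Deforming $\gamma$ through such loops conjugates it by a finite braid, and so does not affect $\cZ$.

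Given two loops $\gamma,\gamma'$, we view $w$ as a periodic matching between the lifted points of $\gamma$ and those of $\gamma'$. Then \eqref{sigma} says that $\cZ(\gamma,\gamma')$ is a sum over \emph{periodic histories} of matchings, each weighted by $\omega$ of its initial matching, with the following rule.
\begin{itemize}
\item[$(*)$] At a crossing in either loop, the two points may keep their partners, with a factor $1$. If the partner of the higher point lies to the left of the partner of the lower point, they may instead trade partners, with a factor $\pm\eps$ according to the sign of the crossing.
\end{itemize}

The \emph{stack} of a sequence of loops is obtained by placing each one above the next. For positive primitive $v=(r,d)$ let $\gamma_v$ be the loop with positions $\alpha+(j+d\tau)/r$, where $j\in\Z$, $0\leq\tau\leq1$, and $\alpha$ is generic. Let $\gamma^\pm_I$ be the stack of the $\gamma_{\pm v_i}$ in the order of Definition \ref{Omega}. Faster points are higher, so all its crossings are positive. We put $\cZ_I=\cZ(\gamma_I^-,\gamma_I^+)$, or $0$ if the two loops have different numbers of points. We define $\cZ^c_I\in\Z[\eps][[a,b]]$ from the $\cZ_I$ as in \eqref{conn}. These series vanish unless $I$ is closed, since a periodic history forces the two loops to have the same total displacement.

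Take a configuration whose heights decrease with the labels $1,\dots,r$, and let $X_j$ move the $j$-th point once to the right at constant height. These are the Bernstein elements. They commute, $\sigma_iX_{i+1}\sigma_i=X_i$, and $\sigma_i$ commutes with the other $X_j$. Symmetric Laurent polynomials in the $X_j$ are central. The stack of $\gamma_{(1,d_1)},\dots,\gamma_{(1,d_r)}$ is $X^d$.

\begin{lem}\label{skein}
If $\gamma^\pm_I$ have $r$ points each, then $\cZ_I=\eps^{|I|-2r}\cZ(P^-_I(X),P^+_I(X))$.
\end{lem}
\begin{proof}
Take $u,u'$ as in \eqref{Pv}. The two stacks of $\gamma_u$ and $\gamma_{u'}$ have exactly one crossing, which is positive when $\gamma_u$ is on top. As $\sigma_i-\sigma_i^{-1}=\eps$, their difference is $\eps$ times a loop without crossings, and this loop deforms to $\gamma_{u+u'}$. The same identity holds in a layer of any larger stack. So by induction we may replace each $\gamma_v$, $v=(r_0,d_0)$, by $\eps^{1-r_0}P_v(X)$.
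\end{proof}

\begin{lem}\label{centre}
For a symmetric Laurent polynomial $F$ we have $\cZ(A,F(X)B)=\cZ(F(X^{-1})A,B)$.
\end{lem}
\begin{proof}
Let $\gamma^\dagger$ be obtained from $\gamma$ by reversing time and heights. Then $\gamma'$ and $\gamma^\dagger$ have the same effect on the identity permutation, as one checks on generators. The $X_j^\dagger$ are carried to the $X_{r+1-j}^{-1}$ by conjugation with a single finite braid, which reverses the order of the positions. By centrality $F(X)^\dagger=F(X^{-1})$. Thus $F(X)'$ and $F(X^{-1})$ commute with $\mathcal H$ and agree on a cyclic vector, so they are equal.
\end{proof}

\begin{lem}\label{support}
\textup{(i)} Suppose that all points of $\gamma'$ move with velocity at least $\mu$, and that $\cZ(X^d,\gamma')\neq0$. Then $d_1+\dots+d_k\geq k\mu$ for all $k$.

\textup{(ii)} If $d$ and $d'$ are strictly increasing, then
\[
\cZ(X^d,X^{d'})=\delta_{d,d'}\Big(\frac{1-ab}{(1-a)(1-b)}\Big)^r.
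\]
\end{lem}
\begin{proof}
We move the points of $X^d$ at constant speed, from generic initial positions. Fix a periodic history. Let $p_j$ be a lift of the position of the $j$-th point, and $p'_j$ the position of its partner.

(i) Consider $\sum_{j\leq k}(p_j'-p_j)$. It is continuous at a trade in $\gamma'$. It cannot decrease at a trade in $X^d$, because by $(*)$ the higher point receives the partner further to the right. At other times its derivative is at least $k\mu-(d_1+\dots+d_k)$. Since it is periodic, the claim follows.

(ii) Consider $\Psi=\sum_j(p_j-p_j')(\dot p_j-\dot p_j')$. Between crossings its derivative is $\sum(\dot p_j-\dot p'_j)^2$. At each crossing the higher point is the slower one. So a trade in $X^d$ strictly decreases $\sum\dot p_jp_j'$ and leaves the other terms of $\Psi$ unchanged. Thus $\Psi$ jumps upwards, and by symmetry the same holds at a trade in $X^{d'}$. By periodicity there are no trades, and partners have equal velocities. Hence $d=d'$, and the $j$-th point is matched with an arbitrary lift of the $j$-th point. Each $j$ contributes $\sum_{l\geq0}a^l+\sum_{l\geq1}b^l$.
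\end{proof}

For the rest of this section we assume
\begin{equation}\label{special}
0<a,b<1,\qquad q=ab,\qquad (q_1,q_2,q_3)=(a,b,q^{-1}).
\end{equation}

\begin{lem}\label{quadratic}
Let $1\leq i<r$, and let $F$ be a Laurent polynomial symmetric in the variables $i,i+1$. Then $\cZ(F(X)\zeta(X_i,X_{i+1}),B)=0$ for all $B$. The same holds with the two arguments exchanged.
\end{lem}
\begin{proof}
Let $\omega_j=\pi^j\omega\pi^{-j}$. Its entries are $a^{\#\{l>j\,:\,w(l)\leq0\}}b^{\#\{l\leq j\,:\,w(l)>0\}}$. So $a\omega_j(w)/\omega_{j-1}(w)$ is $1$ if $w(j)\leq0$, and is $q$ if $w(j)>0$. Let $S=(\sigma_i+s^{-1})/(s+s^{-1})$, an idempotent. We claim that
\begin{equation}\label{key}
S\big((1+q)a\,\omega_i-q\,\omega_{i-1}-a^2\omega_{i+1}\big)S=0.
\end{equation}
Take $w$ with $w(i)<w(i+1)$. On the span of $w$ and $ws_i$ the operator $S$ has rank one and diagonal entries $q/(1+q)$, $1/(1+q)$, while $\omega_{i-1}$ is a scalar, which we divide out. According as none, one or both of $w(i),w(i+1)$ are positive, $(1+q)S\,a\omega_iS$ is $1+q$, $2q$ or $q+q^2$ times $S$, and $a^2\omega_{i+1}$ is $1$, $q$ or $q^2$. This proves \eqref{key}.

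The loop $\Theta_j=(X_1\cdots X_j)^{-1}$ is $\pi^{-j}$ followed by a finite braid, so $\omega_j=\Theta_j^{-1}\omega\,\Theta_j$. Moreover $\Theta_{i-1}$ and $\Theta_{i+1}$ commute with $\sigma_i$. Write $\varphi=\cZ(-,B)$ and $F=F(X)$. Multiplying \eqref{key} by $FB'$, taking the trace and dividing by $a$, we find
\begin{equation}\label{ranktwo}
(1+q)\,\varphi(FX_i^{-1}SX_i)=(a+b)\,\varphi(FS).
\end{equation}
We check in the Appendix that this implies $\varphi(F\zeta(X_i,X_{i+1}))=0$. The last statement follows by exchanging $a$ and $b$.
\end{proof}

\begin{prop}\label{pairing}
Under \eqref{special} we have $\cZ(A(X),B(X))=\eps^{2r}\bra A,B\ket$. Consequently $\cZ^c_I=\eps^{|I|}Z^c_I$.
\end{prop}
\begin{proof}
Put $R_B=\sum_d\cZ(X^d,B(X))z^d$, so that the left hand side is $\CT[A(z^{-1})R_B]$. By Lemma \ref{support}(i), and since the total displacements must agree, $R_B$ lies in the domain
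\[
\mathbb A=\C[[z_1/z_2,\dots,z_{r-1}/z_r]][z_1^{\pm1},\dots,z_r^{\pm1}].
\]
By Lemma \ref{centre} the map $B\mapsto R_B$ is linear over the symmetric Laurent polynomials. The differences $z_i-z_j$ are invertible in $\mathbb A$, so Galois theory gives unique $c_\sigma\in\mathbb A$ with $R_B=\sum_\sigma c_\sigma\,\sigma(B)$.

We first find $c_1$. Fix $d_0\in\Z^r$, let $\rho=(1,2,\dots,r)$, and take $B=z^{N\rho}$ with $N\gg0$. For $\sigma\neq1$ some initial partial sum of $\rho-\sigma\rho$ is negative, so $c_\sigma\sigma(B)$ does not contain the monomial $z^{d_0+N\rho}$. Hence the coefficient of $z^{d_0}$ in $c_1$ is $\cZ(X^{d_0+N\rho},X^{N\rho})$. Since
\begin{equation}\label{norm}
\frac{1-ab}{(1-a)(1-b)}=\frac{\eps^2}{\kappa},
\end{equation}
Lemma \ref{support}(ii) gives $c_1=\eps^{2r}\kappa^{-r}$.

By Lemma \ref{quadratic}, $R_B=0$ for $B=F\zeta(z_i,z_{i+1})$ with $F$ invariant under $s_i$. Distinct cosets $\sigma\bra s_i\ket$ give distinct, hence linearly independent, homomorphisms on the ring of such $F$. Therefore
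\[
c_\sigma\,\sigma\big(\zeta(z_i,z_{i+1})\big)+c_{\sigma s_i}\,\sigma\big(\zeta(z_{i+1},z_i)\big)=0.
\]
This says that $c_\sigma/\sigma(W)$ does not depend on $\sigma$, which proves the first claim. The second follows from Lemma \ref{skein}.
\end{proof}

\section{Spectral curves}\label{spectral}

In this section $k=\F_q$, $s=\sqrt q$, and $a,b$ are independent formal variables. Fix a closed $I$, and let $\Lambda^\pm\subset\R$ be the sets of initial positions of $\gamma^\pm_I$.

A \emph{filtered bundle} is a free $k[x^{\pm1}]$-module $U$ of rank $r$, with a valuation $\eta^-$ on $U\otimes k((x))$ and a degree function $\eta^+$ on $U\otimes k((x^{-1}))$. We require that $\eta^\pm(xu)=\eta^\pm(u)+1$ and that $\eta^\pm$ have set of values $\Lambda^\pm$. Thus $\eta^\pm$ are complete flags of lattices, and their graded pieces are lines. The lattices $\{\eta^->0\}$ and $\{\eta^+<0\}$ extend $U$ to a vector bundle $V$ on $\PP^1$.

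By the Birkhoff decomposition, $U$ has a $k$-basis $(u_i)_{i\in\Z}$ adapted to both flags, with $u_{i+r}=xu_i$, such that $\eta^-(u_i)$ has label $i$ and $\eta^+(u_i)$ has label $w(i)$. The bijection $w$ classifies the filtered bundle, and $h^j(V)=h^j(w)$. An automorphism acts by the same scalar on the two graded lines spanned by $u_i$, and these scalars are arbitrary for $1\leq i\leq r$.

For $p\in\Lambda^\pm$ let $\mu(p)$ be the velocity of the point of $\gamma_I^\pm$ which starts at $p$. We call $y\in\Aut(U)$ \emph{admissible} if for each $\eta=\eta^\pm$ there is a basis of the completion, adapted to both $\eta$ and $\eta\circ y$, whose elements satisfy $\eta(yu)=\eta(u)+\mu(\eta(u))$. In other words, the relative position of the flags $\eta^\pm$ and $\eta^\pm\circ y$ is the affine permutation underlying $\gamma^\pm_I$. The following is a form of the Hodge--Newton decomposition.

\begin{lem}\label{slopes}
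Let $y$ be admissible and $\eta=\eta^\pm$. The completion of $U$ is an $\eta$-orthogonal sum of $y$-stable subspaces $U_\mu$. On $U_\mu$ we have $\eta\circ y=\eta+\mu$, and the values of $\eta$ are the $p$ with $\mu(p)=\mu$.
\end{lem}
\begin{proof}
We treat $\eta^-$; for $\eta^+$ use $x^{-1}$ and $-\eta^+$. Let $\mu=d_0/r_0$ be the least velocity. Then $y$ induces maps $\gr_p\to\gr_{p+\mu}$, which are bijective if $\mu(p)=\mu$ and zero otherwise. The set of $p$ with $\mu(p)=\mu$ is invariant under translation by $\mu$. So $\theta=y^{r_0}x^{-d_0}$ does not decrease $\eta$, and $\gr\theta$ is invertible on these lines and zero on the others.

By Hensel's lemma the corresponding projector lifts to an idempotent of $k[[x]][\theta]$. This idempotent does not decrease $\eta$, so it splits off $U_\mu$ orthogonally. Both $\eta$ and $\eta\circ y$ split accordingly, so their relative position on the complement is the one given by the remaining points. We conclude by induction.
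\end{proof}

\noindent Let $i\in I$, with $\pm v_i=(r_i,d_i)$ positive. The operator $y^{r_i}x^{-d_i}$ acts by a single scalar $\theta_i\in k^*$ on all the graded lines belonging to $\gamma_{\pm v_i}$, since $x$ and $y$ permute these lines transitively. We put
\[
t_i(y)=-\theta_i\ \text{ if $-v_i$ is positive},\qquad t_i(y)=-\theta_i^{-1}\ \text{ if $v_i$ is positive}.
\]
The determinant of $y$ is a monomial in $x$. Comparing its leading coefficients at $0$ and $\infty$ gives
\begin{equation}\label{menelaus}
\prod_{i\in I}t_i(y)=1.
\end{equation}
For $t\in(k^*)^I$ define
\[
N_I(t)=\sum_{(U,\eta^\pm)}a^{h^0(V)}b^{h^1(V)}\,\frac{\#\{y\text{ admissible}:t(y)=t\}}{|\Aut(U,\eta^\pm)|}.
\]
We omit $I$ from the notation when $I=\{1,\dots,n\}$.

\begin{lem}\label{sheaves}
For generic $t$ we have $(q-1)N(t)=\sum_{f\in B_t(k)}\sum_Fa^{h^0(F)}b^{h^1(F)}$, where $F$ runs over the isomorphism classes of torsion-free sheaves of rank one on $C_f$.
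\end{lem}
\begin{proof}
Suppose that $t(y)=t$. Lemma \ref{slopes} gives the Newton polygons and initial forms of the characteristic polynomial of $y$ at $x=0$ and $x=\infty$. They show that, up to a monomial, it is an element $f$ of $B_t$. As $f$ is irreducible, $U$ is a torsion-free module of rank one over $k[x^{\pm1},y^{\pm1}]/(f)$.

The $\theta_i$ belonging to one side of $\Delta$ are distinct. So Hensel's lemma splits each $U_\mu$ orthogonally into subspaces $U_i$. Here $U_i$ is the stalk of $U$ over the local field of $C_f$ at the $i$-th boundary point, and has dimension one over this field. A suitable monomial in $x,y$ is a uniformizer, and it shifts $\eta^\pm$ by exactly $\mp1/r_i$. Since the set of values of $\eta^\pm$ on $U_i$ is prescribed, giving $\eta^\pm$ on $U_i$ is the same as giving a lattice in $U_i$. These lattices extend $U$ to a torsion-free sheaf $F$ on $C_f$, and $V=x_*F$.

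Conversely, every pair $(f,F)$ gives a filtered bundle with an admissible $y$. This is an equivalence of groupoids, and $\Aut F=k^*$.
\end{proof}

Let $\nu_I$ be the total number of crossings of $\gamma_I^-$ and $\gamma_I^+$. It is the sum of $|\det(v_i,v_j)|$ over the pairs in $I$ which belong to the same loop. For the full set this sum is twice the area of $\Delta$, so $\nu=2g+n-2$ by Pick's formula.

\begin{lem}\label{characters}
Let $c_1,\dots,c_n\colon k^*\to\C^*$ be characters, and let $J$ run over the level sets of $i\mapsto c_i$. Then
\[
s^{-\nu}\sum_tN(t)\prod_ic_i(t_i)=\prod_J\cZ_J.
\]
\end{lem}
\begin{proof}
We work at first with any closed $I$, and colour the points of $\gamma_{\pm v_i}$ by $c_i$. A \emph{frame} of a filtered bundle is an $x$-equivariant choice of a vector in each graded line. Consider the span of the isomorphism classes of framed filtered bundles, with the following relation: scaling the frame by $\lambda$ at a point of colour $c$ multiplies the class by $c(\lambda)$ if the point is in $\Lambda^-$, and by $c(\lambda)^{-1}$ if it is in $\Lambda^+$. By the description of automorphisms, this space has a basis $[w]$ indexed by the matchings which preserve colours, framed by the $u_i$.

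To a crossing we attach the following operator. Forgetting the lattice between the two points leaves a plane $E$, in which that lattice was a line $\ell$. We sum over the $q$ lines $\ell'\neq\ell$, and transport the frame by $\ell'\cong E/\ell$ and $\ell\cong E/\ell'$. Let $\tilde w$ be the matching in which both points keep their partners.

The flag at the other end of $\PP^1$ singles out a line $k\beta_1\subset E$, where $\beta_1,\beta_2$ are the two basis vectors $u_i$ which span $E$. The maps $\beta_2\mapsto\beta_2+\lambda\beta_1$ preserve all the remaining lattices. There are two cases.
\begin{itemize}
\item If the matching reverses the order of the two points, then $\ell=k\beta_1$, and the result is $q[\tilde w]$.
\item Otherwise $\ell=k\beta_2$. The line $k\beta_1$ gives $[\tilde w]$. For $\lambda\neq0$ the line $k(\beta_1+\lambda\beta_2)$ gives the matching with partners traded, with two frame vectors scaled by $\lambda$ and $-\lambda^{-1}$. These $q-1$ terms vanish if the two colours differ. Each has coefficient $c(-1)$ if both colours are $c$.
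\end{itemize}
Divide each crossing operator by $s$, and multiply $[w]$ by $s^{-l(w)}$, where $l(w)$ is the number of inversions of $w$ modulo translation. We obtain the rule $(*)$, except that only points of the same colour $c$ may trade, with a factor $c(-1)\eps$. The weight $\omega$ is multiplicative over colours. So the weighted trace $\cZ_I(c)$ of the composite along $\gamma^\pm_I$ is the product, over the colours, of the traces for the corresponding one-coloured subloops.

We now compute $\cZ_I(c)$ in a second way. Two lifted points of $\gamma_I^\pm$ cross at most once, so the words are reduced. Hence, before division by $s^{\nu_I}$, the composite is the sum over all pairs of flags in the prescribed relative positions, and the frame is transported by any common adapted basis. An isomorphism from the new filtered bundle to the old one is precisely an admissible $y$. By Lemma \ref{slopes} it scales the frame along $\gamma_{\pm v_i}$ by factors with product $\theta_i$. Matchings which do not preserve colours contribute zero to the resulting sum over $y$, as we see by composing $y$ with diagonal automorphisms. Thus
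\[
\cZ_I(c)=s^{-\nu_I}\sum_tN_I(t)\prod_{i\in I}c_i(-t_i).
\]
For a constant colour $c$ this equals $c(-1)^{|I|}\cZ_I$, by \eqref{menelaus} and the case $c=1$. Substituting in the product over colours, the signs $c_i(-1)$ cancel and the Lemma follows.
\end{proof}

\begin{prop}\label{BN}
For generic $t\in(\F_q^*)^n$ we have
\[
q^{-g}\sum_{f\in B_t(\F_q)}\sum_Fa^{h^0(F)}b^{h^1(F)}=\eps^{2-n}\cZ^c.
\]
Moreover $(1-a)(1-b)\cZ^c\in\Z[\eps,a,b]$.
\end{prop}
\begin{proof}
The product in Lemma \ref{characters} is the sum of $\prod\cZ^c_J$ over all partitions on whose blocks $i\mapsto c_i$ is constant. Fourier inversion on $(k^*)^n$ gives
\[
s^{-\nu}N(t)=(q-1)^{-n}\sum_{\text{partitions}}\ \prod_J\Big(\cZ^c_J\sum_c c\big(\textstyle\prod_{i\in J}t_i\big)^{-1}\Big).
\]
A proper block contributes zero: either it is not closed, or the character sum vanishes by genericity. So $N(t)=s^\nu(q-1)^{1-n}\cZ^c$. The formula follows from Lemma \ref{sheaves}, since $\nu=2g+n-2$ and $q-1=s\eps$.

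The number of $F$ on $C_f$ with given Euler characteristic $\chi$ is finite. It does not depend on $\chi$, because $C_f$ has a smooth rational point. If $h^0(F)$ and $h^1(F)$ are both nonzero, then $\mathcal O\subset F\subset\omega_{C_f}$, and both are at most $g$. So the left hand side times $(1-a)(1-b)$ is a polynomial of degree bounded in terms of $g$. This holds for infinitely many $q$, which proves the last claim.
\end{proof}

\section{Some refined stable pair invariants}\label{results}

We can now prove the formula announced in the Introduction.

\begin{thm}\label{main}
For every lattice polygon $\Delta$, the function $\Omega_\Delta$ is a Laurent polynomial with integer coefficients, symmetric in $q_1,q_2,q_3$. For every finite field $\F_q$ and generic $t\in(\F_q^*)^n$,
\[
\frac1{q^g}\sum_{f\in B_t(\F_q)}L_f(T)=T^g\,\Omega_\Delta(qT,\,T^{-1},\,q^{-1}).
\]
\end{thm}
\begin{proof}
By Proposition \ref{BN}, $\cZ^c$ is a rational function with denominator $(1-a)(1-b)$. By Proposition \ref{pairing} and \eqref{norm},
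\begin{equation}\label{restrict}
\eps^{2-n}\cZ^c=\frac{1-ab}{(1-a)(1-b)}\,\Omega_\Delta(a,b,q^{-1})
\end{equation}
when $0<a,b<1$ and $s^2=ab$. Hence \eqref{restrict} is an identity of rational functions on the surface $s^2=ab$. It shows that $\Omega_\Delta$ has no pole along $q_1=1$. By symmetry it has none along $q_2=1$ or $q_3=1$, so $\Omega_\Delta\in\Z[q_1^{\pm1},q_2^{\pm1}]$.

Now put $a=qT$ and $b=T^{-1}$, so that $a^{h^0(F)}b^{h^1(F)}=q^{h^0(F)}T^{\chi(F)}$. Fix $f$, and let $J_f$ be the number of sheaves on $C_f$ with a given Euler characteristic. Those with $\chi<-g$ have no sections, and contribute $J_f\sum_{\chi<-g}T^\chi$. As a rational function this equals $-J_f\sum_{\chi\geq-g}T^\chi$. So the rational function $\sum_Fa^{h^0}b^{h^1}$ specializes to
\[
\sum_F\big(q^{h^0(F)}-1\big)T^{\chi(F)}.
\]
The curve $C_f$ is integral and Gorenstein. Dualizing therefore identifies sheaves $F$ with $\chi(F)=j+1-g$, together with a nonzero section up to scale, with points of $C_f^{[j]}$ (see \cite{PT}). The last sum is thus
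\[
\frac{(q-1)\,T^{1-g}L_f(T)}{(1-T)(1-qT)}=\frac{1-ab}{(1-a)(1-b)}\,T^{-g}L_f(T).
\]
We average over $f$, and compare with Proposition \ref{BN} and \eqref{restrict}.
\end{proof}

\noindent In particular $\Omega_\Delta$ does not depend on the coordinates chosen in section \ref{algebra}.

For generic $t\in(\C^*)^n$ let $\mathcal C^{[j]}$ be the relative Hilbert scheme of the family of curves over $B_t$, and $\mathcal J$ its relative compactified Jacobian. We write $[Y]$ for the compactly supported Hodge--Deligne polynomial of $Y$, and $q$ for that of the affine line.

\begin{cor}\label{hodge}
The polynomials $[\mathcal C^{[j]}]$ and $[\mathcal J]$ depend only on $q$, and
\[
\sum_{j\geq0}[\mathcal C^{[j]}]\,T^j=\frac{(qT)^g\,\Omega_\Delta(qT,T^{-1},q^{-1})}{(1-T)(1-qT)},\qquad [\mathcal J]=q^g\,\Omega_\Delta(q,1,q^{-1}).
\]
Consequently the topological Euler characteristics satisfy
\[
(1-T)^2\sum_{j\geq0}\chi(\mathcal C^{[j]})\,T^j=[\mathcal J]\big|_{q=T}.
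\]
\end{cor}
\begin{proof}
We spread out over a finitely generated ring on which $t$ remains generic. Theorem \ref{main} gives the number of points of $\mathcal C^{[j]}$ over every finite field to which this ring maps. It also gives that of $\mathcal J$: we have $J_f=L_f(1)$, because $C_f^{[j]}$ is a $\PP^{j-g}$-bundle over the compactified Jacobian for $j\gg0$. By Katz's theorem (\cite{HV}, Appendix), a polynomial which gives all these counts is the Hodge--Deligne polynomial. For the last formula set $q=1$ and use $\Omega_\Delta(T,T^{-1},1)=\Omega_\Delta(T,1,T^{-1})$.
\end{proof}

\begin{exa}
Let the $v_i$ be $\pm(1,0)$ and $\pm(1,g+1)$. The curves are $y^2+A(x)y+cx^{g+1}=0$, where $\deg A=g+1$. The nonzero coefficients $c,A_0,A_{g+1}$ are fixed, with $A_0A_{g+1}\neq c$. By \eqref{form},
\[
\bra e_{g+1}e_0,e_{g+1}e_0\ket=\kappa^{-2}(1+\psi_{g+1}),
\]
where $\psi_l$ is the coefficient of $u^l$ in $\psi(u)=1+\kappa u(1+u)/\prod_l(1-q_lu)$. The first term is the disconnected part. So $\Omega_\Delta=h_g+h_{g-1}$, a sum of two complete symmetric polynomials in $q_1,q_2,q_3$. For $g=2$ the average of $L_f$ begins
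\[
1+(1+q^{-1})T+(q+q^{-1}+q^{-2})T^2,
\]
which agrees with a direct count of subschemes of length at most two.
\end{exa}

\begin{exa}
For plane curves of degree $d$ we may take $d$ copies of each of $(1,0)$, $(1,1)$ and $(-2,-1)$. Writing $\Omega_d$ for the resulting polynomial, \eqref{conn} becomes
\[
\sum_{d\geq1}\frac{\Omega_d}{\kappa}\,\frac{u^d}{(d!)^3}=\log\sum_{d\geq0}\big\bra(e_1e_0-e_0e_1)^d,\;e_1^de_0^d\big\ket\frac{u^d}{(d!)^3}.
\]
This gives the exact first moment of the $L$-polynomials of plane curves of degree $d$ through $3d$ generic rational points of the coordinate triangle.
\end{exa}

\begin{rmk}
Proposition \ref{BN} also shows that each Brill--Noether stratum of $\mathcal J$ has a number of points which is polynomial in $q$, independent of the generic $t$, and given by a finite sum over histories.
\end{rmk}

\subsection{Relation to wall-crossing}\label{wall}
Suppose that $v_1,\dots,v_{n-1}$ are positive, numbered by decreasing slope, with sum $v=-v_n$. There are then no proper closed subsets, so $\Omega_\Delta=\kappa\bra P_v,P_{v_1}\cdots P_{v_{n-1}}\ket$. We recall two facts about $\mathcal E$.
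\begin{itemize}
\item It has generators $P_u$ for all positive $u$, whose products in order of increasing slope form a basis, with structure constants regular at $q_3=1$ (\cite{BS} sections 5 and 6).
\item At $q_3=1$ it becomes the enveloping algebra of the positive half of the quantum torus Lie algebra with parameter $q=q_1$, and $P_u=\hat e_u/(q^{1/2}-q^{-1/2})$ for primitive $u$ \cite{MS1}.
\end{itemize}
By Lemma \ref{support}(i) with $\gamma'=\gamma_v$, and the symmetry of the pairing, $P_v$ is orthogonal to all the other basis elements. The periodic histories for $(\gamma_v,\gamma_v)$ are the translations $w(i)=i+l$, so $\bra P_v,P_v\ket=\kappa^{-1}$ by \eqref{norm}. Hence $\Omega_\Delta$ is the coefficient of $P_v$ in $P_{v_1}\cdots P_{v_{n-1}}$.

At $q_3=1$ this coefficient can be read off from the slope-ordered factorization of $\prod_i(1+u_iP_{v_i})$, where $u_i^2=0$. By \cite{FS} Lemmas 4.3 and 4.7, it is the Block--G\"ottsche count $\widehat N^{\rm trop}$ of rational curves with fixed ends $v_1,\dots,v_{n-1}$ of weight one. The symmetry of $\Omega_\Delta$ and Corollary \ref{hodge} now give
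\[
[\mathcal J]=q^g\,\widehat N^{\rm trop}.
\]
This is an analogue, for the open surface, of the equality proposed in \cite{FS} section 5.4.

For example, the partitions $(1+1,1+1+1)$ considered there correspond to a triangle with $g=1$ and $n=6$. Each point of the torus lies on exactly one curve, so $\Omega_\Delta=q_1+q_2+q_3+3$. Setting any one of the $q_l$ equal to $1$ gives their value $q+4+q^{-1}$.

\subsection{Multiple points}
We have treated every polygon, but only simple, rational, generic boundary points. Points of higher multiplicity, which correspond to general partitions in \cite{FS}, would require partial flags in section \ref{spectral} and the generators $P_u$ with $u$ not primitive. We expect Theorem \ref{main} to persist, with a plethystic logarithm in place of \eqref{conn}, but we do not prove this here. Nor do we treat point conditions in the interior of the torus.

\appendix
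\section{}

We complete the proof of Lemma \ref{quadratic}. Write $X=X_i$, $Y=X_{i+1}$, $S_+=S$ and $S_-=1-S$. The functional $\varphi$ is invariant under conjugation by $\sigma_i$, so $\varphi(A)=\varphi(S_+AS_+)+\varphi(S_-AS_-)$.

For a Laurent polynomial $G(X,Y)$ we have $S_\pm GS_\pm=\alpha_\pm(G)S_\pm$, where
\[
\alpha_+(G)=\frac1{1+q}\operatorname{Sym}\Big(G\,\frac{qX-Y}{X-Y}\Big),\qquad \alpha_-(G)=\frac1{1+q}\operatorname{Sym}\Big(G\,\frac{X-qY}{X-Y}\Big),
\]
and $\operatorname{Sym}$ is the sum over the two orderings of $X,Y$. Indeed both sides are linear over symmetric Laurent polynomials, and the case $G=Y$ follows from $\sigma_iY\sigma_i=X$, which gives $S_\pm XS_\pm=q^{\pm1}S_\pm YS_\pm$. In particular
\[
\alpha_\pm(X^{-1})\,\alpha_\pm(X)=\varrho,\qquad \varrho=\frac{q(X+Y)^2}{(1+q)^2XY}.
\]
So the two diagonal blocks of $X^{-1}S_+X$ are $\varrho S_+$ and $(1-\varrho)S_-$. Replacing $F$ by $(1+q)XYF$ in \eqref{ranktwo}, we find
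\begin{equation}\label{blocks}
\varphi(FK_+S_+)=\varphi(FK_-S_-),
\end{equation}
where
\begin{align*}
K_+&=q(X+Y)^2-(1+q)(a+b)XY,\\
K_-&=q(X+Y)^2-(1+q)^2XY=(qX-Y)(X-qY).
\end{align*}

Now $q\zeta(X,Y)=(qX-Y)H$ with $H=X^2-(a+b)XY+qY^2$. Let $\bar H$ be $H$ with $X$ and $Y$ exchanged. Then
\begin{align*}
(1+q)\,\alpha_+(q\zeta)&=\frac{(qX-Y)^2H-(X-qY)^2\bar H}{X-Y}=(q-1)(X+Y)K_+,\\
(1+q)\,\alpha_-(q\zeta)&=K_-\,\frac{H-\bar H}{X-Y}=-(q-1)(X+Y)K_-.
\end{align*}
Applying \eqref{blocks} to $(X+Y)F$ gives $\varphi(F\zeta(X,Y))=0$, as required.

\end{document}
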